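# A simulation theorem for direct products of two infinite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ and $H$ be infinite finitely generated groups. We prove that the pullback to $G\times H$ of every effectively closed $G$-subshift is sofic. Barbieri's geometric simulation theorem uses two auxiliary factors, and for general groups a single one was known to suffice only under non-amenability and decidability assumptions. We then determine exactly which $G$-subshifts have a sofic pullback. We also show that $G\times H$ carries a non-empty strongly aperiodic subshift of finite type (SFT) if and only if the complement of its word problem is enumeration reducible to its word problem. In particular, it carries one whenever $G$ and $H$ have decidable word problem.

## 1 Introduction

A simulation theorem replaces an algorithm by finitely many local rules, at the price of enlarging the acting group. Hochman [16] proved that every effectively closed $\mathbb Z^d$-action on a closed subset of $\{0,1\}^{\mathbb N}$ is a factor of a subaction of a $\mathbb Z^{d+2}$-SFT. For subshifts the price is lower: by Aubrun and Sablik [3] and Durand, Romashchenko and Shen [15], an effectively closed $\mathbb Z$-subshift becomes sofic when it is pulled back to $\mathbb Z^2$.

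Hochman's theorem has a counterpart on arbitrary finitely generated groups. After work with Sablik on semidirect products [6], Barbieri [4] showed that every effectively closed $G$-action is a factor of the $G$-subaction of a $(G\times H_1\times H_2)$-SFT, for any two infinite finitely generated groups $H_1,H_2$.

The version with one auxiliary factor has been harder to generalize. Barbieri, Sablik and Salo [8] obtained it for $G\times H$ when the word problem is decidable and one of the two groups is non-amenable. These are the two results on direct products recorded in the recent account of Barbieri and Bitar [5, Theorem 2.38]. They leave out products of two amenable groups, already when $H=\mathbb Z$. We settle the general case.

**Theorem 3.1.** *Let $G$ and $H$ be infinite finitely generated groups. The pullback to $G\times H$ of every effectively closed $G$-subshift is sofic. More generally, every split $(G\times H)$-subshift defined by a recursively enumerable set of forbidden pairs is sofic.*

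Here a subshift is *split* if its configurations have the form $(g,h)\mapsto(x(g),y(h))$. Nothing is assumed about the word problems, and the groups need not be recursively presented.

As in [4], we use Toeplitz sequences and the grids that Jeandel [18] built from a theorem of Seward [19]. A single grid sees only one path in $G$, so something more is needed to test patterns that leave this path. We treat $H$ as time and broadcast one instruction at a time to all of $G$. Compactness forces long tests to be interrupted by short ones, so unboundedly many tests are in progress at once. They all share one register, which each test uses without knowing its contents and afterwards restores. The idea of such a borrowed register comes from the straight-line programs of Ben-Or and Cleve [9] and from catalytic computation [11].

Theorem 3.1 can be upgraded to an exact criterion, stated with enumeration reducibility $\le_e$.

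**Theorem 4.3.** *Let $G$ and $H$ be infinite finitely generated groups. A split subshift is sofic if and only if it is defined by a set of forbidden pairs $\mathcal C\le_e \mathrm{WP}(G\times H)$. In particular, if $G$ and $H$ are recursively presented, a $G$-subshift has a sofic pullback if and only if it is effectively closed.*

For actions that need not be expansive we obtain the following.

**Theorem 4.4.** *Let $G$ and $H$ be finitely generated groups with $H$ infinite, and let $(X,T)$ be an effectively closed $G$-dynamical system. Its pullback to $G\times H$ is a factor of an SFT in each of the following cases:*

- *(a) $G$ is infinite and $(X,T)$ is a factor of an effectively closed subshift;*
- *(b) $G$ is non-amenable;*
- *(c) $H$ is the direct product of two infinite groups.*

Case (c) contains the main theorem of [4]. Case (b) is [8, Theorem 1.3] with the decidability hypothesis removed. Some restriction is necessary: if $H$ has more than one end and both groups are recursively presented, then (a) is the exact condition for infinite $G$ (Proposition 4.5).

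Our main application concerns strongly aperiodic SFTs, those on which the shift acts freely. Berger [10] found the first ones, on $\mathbb Z^2$. An infinite finitely generated group carrying one must be one-ended [14], and the complement of its word problem must be enumeration reducible to its word problem [17]. Among direct products of infinite groups with decidable word problem, they are known to exist for three factors [4], for two factors one of which is non-amenable [8], and for certain groups $G\times\mathbb Z$ [17]. The general case of two factors was raised in [4, Section 4.2]. We show that Jeandel's obstruction is the only one.

**Theorem 4.6.** *Let $G$ and $H$ be infinite finitely generated groups. Then $G\times H$ admits a non-empty strongly aperiodic SFT if and only if $\mathrm{coWP}(G\times H)\le_e\mathrm{WP}(G\times H)$. In particular, it admits one if $G$ and $H$ have decidable word problem.*

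## 2 Preliminaries

Throughout, $G$ and $H$ have finite symmetric generating sets $S_G$ and $S_H$ containing the identity. A word is identified with the element it represents whenever it is multiplied. We write $\mathrm{WP}(G)\subset S_G^*$ for the set of words representing $1_G$, and $\mathrm{coWP}(G)$ for its complement.

A *$G$-dynamical system* $(X,T)$ is an action of $G$ by homeomorphisms on a compact metrizable space. A *factor map* is a continuous equivariant surjection. The *pullback* of $(X,T)$ to $G\times H$ is the system in which $(g,h)$ acts as $T^g$.

For a finite alphabet $A$, the shift on $A^G$ is given by $\sigma^g(x)(g')=x(g^{-1}g')$. A *subshift* is a closed invariant subset. It is an *SFT* if it is defined by finitely many forbidden patterns, and *sofic* if it is a factor of an SFT. Every sofic subshift is the image of a nearest neighbour SFT under a $1$-block map. Soficity is preserved by products, subshift factors, automorphisms of the group, and the addition of finitely many forbidden patterns. We identify the pullback of a subshift $X$ with the subshift of configurations $(g,h)\mapsto x(g)$, $x\in X$.

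**Definition 2.1.** A *pattern coding* is a finite set $p\subset S_G^*\times A$. It *appears in $x\in A^G$ at $g$* if $x(gw)=a$ for all $(w,a)\in p$. For a set $\mathcal C$ of codings, $X_{\mathcal C}$ is the subshift of configurations in which no member of $\mathcal C$ appears anywhere. A subshift is *effectively closed* if it equals $X_{\mathcal C}$ for a recursively enumerable $\mathcal C$.

This is the definition used in [4]; in [8] it is called "effectively closed by patterns". The empty coding appears everywhere. For a word $v$ we put $vp=\{(vw,a):(w,a)\in p\}$, so that $vp$ appears at $g$ if and only if $p$ appears at $gv$.

**Definition 2.2.** For $x\in A^G$ and $y\in B^H$ let $(x\otimes y)(g,h)=(x(g),y(h))$. A $(G\times H)$-subshift is *split* if all its configurations have this form. For a set $\mathcal C$ of pairs of codings, let
$$Z_{\mathcal C}=\{x\otimes y:\ \text{there is no }(p,q)\in\mathcal C\text{ such that $p$ appears in $x$ and $q$ appears in $y$}\}.$$

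Every split subshift is of the form $Z_{\mathcal C}$. Pullbacks of $G$-subshifts are the case $|B|=1$.

A subset of a Cantor space is *effectively closed* if its complement is the union of a recursively enumerable family of cylinders. A system $(X,T)$ with $X\subset\{0,1\}^{\mathbb N}$ is *effectively closed* if the graph of $T^s$ is effectively closed for each $s\in S_G$.

For sets of finite objects, $U\le_e V$ means that there is a recursively enumerable set $W$ of pairs $(u,D)$, with $D$ finite, such that
$$U=\{u:\ (u,D)\in W\text{ for some }D\subset V\}.$$
This relation is transitive. If $V$ is recursively enumerable, then $U\le_e V$ just says that $U$ is recursively enumerable.

The proof of Theorem 3.1 relies on two published results.

**Theorem 2.3** ([3, 15]). *If $U$ is an effectively closed $\mathbb Z$-subshift, then $\{(i,j)\mapsto u(i): u\in U\}$ is a sofic $\mathbb Z^2$-subshift.*

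**Theorem 2.4** ([19, Theorem 1.4]). *Every infinite finitely generated group $G$ has a permutation $f$ whose orbits are all infinite and for which $\{g^{-1}f(g):g\in G\}$ is finite.*

A *flow* on $G$ is a permutation $f$ with $g^{-1}f(g)\in S_G$ for all $g$. We record it as the configuration $g\mapsto(g^{-1}f^{-1}(g),\,g^{-1}f(g))$. These configurations form an SFT, whose rule is that forward and backward pointers match [18, 4]. Whenever a group is infinite, we enlarge its generating set so that it has a flow with only infinite orbits.

## 3 Simulation with one auxiliary factor

This section is devoted to the main result.

**Theorem 3.1.** *Let $G$ and $H$ be infinite finitely generated groups. If $\mathcal C$ is a recursively enumerable set of pairs of codings, then $Z_{\mathcal C}$ is sofic. In particular, the pullback to $G\times H$ of every effectively closed $G$-subshift is sofic.*

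The proof has four steps. In Section 3.1 we write a program that tests whether a coding appears in $x$ and leaves its register as it found it. In Section 3.2 we interleave infinitely many such programs in a Toeplitz sequence. In Section 3.3 we build a sofic $\mathbb Z^2$-subshift which tells each column which program to follow. In Section 3.4 we lay this subshift on grids in $G\times H$ and run two symmetric machines, one reading $x$ and one reading $y$.

If $\mathcal C$ is empty, then $Z_{\mathcal C}$ is an SFT. Otherwise fix a computable enumeration $(p_k,q_k)_{k\ge0}$ of $\mathcal C$, with repetitions allowed. Give $A$ and $B$ the structure of cyclic groups.

### 3.1 Reading a pattern with a borrowed register

We describe the machine that reads $x\in A^G$. Its set of *instructions* is
$$I_G=S_G\sqcup\{\mathtt{plus},\mathtt{minus},\mathtt{nop},\mathtt{start},\mathtt{save},\mathtt{end}\}\sqcup\{\mathtt{test}_a:a\in A\},$$
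and a *program* is a word over $I_G$.

The machine has a *register* $r\in A^G$, on which each instruction $\iota$ acts by a bijection $M_x(\iota)$:
$$(M_x(s)r)(g)=r(gs)\quad(s\in S_G),\qquad M_x(\mathtt{plus})r=r+x,\qquad M_x(\mathtt{minus})r=r-x.$$
The remaining instructions act as the identity. A program acts by applying its letters from left to right. It is *neutral* if it acts as the identity for every $x$.

Each site $g$ also has a *memory*, made of a *copy* $c\in A$ and a *flag* $b\in\{0,1\}$. When $g$ *executes* an instruction, its memory changes as follows.

- $\mathtt{start}$ sets $b$ to $1$.
- $\mathtt{save}$ sets $c$ to $r(g)$.
- $\mathtt{test}_a$ sets $b$ to $0$ if $r(g)-c\ne a$, and does nothing otherwise.
- All other instructions leave the memory unchanged.

For $w=s_1\cdots s_m\in S_G^*$ and a coding $p$, define
$$\mathrm{Add}(w)=s_1^{-1}\cdots s_m^{-1}\ \mathtt{plus}\ s_m\cdots s_1,\qquad \mathrm{Sub}(w)=s_1^{-1}\cdots s_m^{-1}\ \mathtt{minus}\ s_m\cdots s_1,$$
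$$\mathrm{Check}(p)=\mathtt{start}\ \Big(\prod_{(w,a)\in p}\mathtt{save}\ \mathrm{Add}(w)\ \mathtt{test}_a\ \mathrm{Sub}(w)\Big)\ \mathtt{end}.$$
The product is a concatenation, taken in lexicographic order.

**Lemma 3.2.** *The program $\mathrm{Check}(p)$ is neutral. Suppose that a site $g$ executes it, starting from an arbitrary register and an arbitrary memory. Then the flag of $g$ at $\mathtt{end}$ is $1$ if and only if $p$ appears in $x$ at $g$.*

*Proof.* The first $m$ letters of $\mathrm{Add}(w)$ turn $r$ into $g\mapsto r(gw^{-1})$. The next letter gives $g\mapsto r(gw^{-1})+x(g)$. The last $m$ letters give
$$g\mapsto r(g)+x(gw).$$
In the same way $\mathrm{Sub}(w)$ subtracts $x(gw)$, so $\mathrm{Check}(p)$ is neutral. Neither subprogram touches the memory. Hence, when $\mathtt{test}_a$ is reached in the factor of $(w,a)$, the register at $g$ minus the copy equals $x(gw)$. The flag survives all the tests exactly when $x(gw)=a$ for every $(w,a)\in p$. ∎

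Since the initial register is arbitrary, a check can be launched in the middle of another one. Since it is neutral, the interrupted check does not notice, provided the two checks use the memories of different sites.

The machine that reads $y\in B^H$, with instruction set $I_H$, is defined in the same way.

### 3.2 Scheduling the programs with Toeplitz sequences

For a non-zero $5$-adic integer $\eta\in\mathbb Z_5$, let $\nu(\eta)$ be its valuation and let $\delta(\eta)\in\mathbb F_5^\times$ be its lowest non-zero digit. Put
$$L_n=5^n+5^{n+1}\mathbb Z_5=\{\eta:\nu(\eta)=n,\ \delta(\eta)=1\}.$$

We define integers $0=n_0<n_1<\cdots$ and programs $P_k,Q_k$ recursively. Given $n_k$, let $P_k$ be the concatenation of the programs $\mathrm{Check}(vp_k)$ over all words $v\in S_G^*$ of length $5^{n_k+1}$. Define $Q_k$ likewise from $q_k$ and $S_H$. Pad both with $\mathtt{nop}$ to a common length $5^{\ell_k}$, with $\ell_k$ minimal, and set
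$$n_{k+1}=n_k+1+\ell_k.$$
All these objects are computable from $k$, and $P_k$ and $Q_k$ are neutral.

Define $\pi_G\colon\mathbb Z_5\setminus\{0\}\to I_G$ as follows. If $\eta\in L_{n_k}$, there is a unique $0\le m<5^{\ell_k}$ with
$$\eta\equiv5^{n_k}+m\,5^{n_k+1}\pmod{5^{n_{k+1}}},$$
and $\pi_G(\eta)$ is the letter of index $m$ in $P_k$, counting from $0$. If $\eta$ lies in no $L_{n_k}$, then $\pi_G(\eta)=\mathtt{nop}$. Define $\pi_H$ in the same way from the programs $Q_k$.

Fix $\beta\in\mathbb Z_5$. A *$k$-block* for $\beta$ is an interval $\{j\in\mathbb Z:j_0<j<j_0+5^{n_k}\}$, where $j_0$ is an integer with $j_0+\beta\in5^{n_k}\mathbb Z_5$. Such blocks exist for every $k$, and $\nu(j+\beta)<n_k$ on each of them.

**Lemma 3.3.** *Consider the sequence $j\mapsto\pi_G(j+\beta)$.*

1. *The word written on a $k$-block is neutral.*
2. *In a $(k+1)$-block, the positions $j$ with $j+\beta\in L_{n_k}$ spell $P_k$. The word strictly between two consecutive such positions is neutral.*

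*The same holds for $\pi_H$ and $Q_k$.*

*Proof.* A $0$-block is empty. Assume (1) for $k$ and take a $(k+1)$-block. Its positions with $j+\beta\in5^{n_k}\mathbb Z_5$ cut it into $k$-blocks, whose words are neutral. At a cutting position we have $n_k\le\nu(j+\beta)<n_{k+1}$. Hence the cutting positions with $j+\beta\in L_{n_k}$ spell $P_k$, and the others carry $\mathtt{nop}$. This proves (2). As $P_k$ is neutral, it also proves (1) for $k+1$. ∎

For a map $F$ from $\mathbb Z_5\setminus\{0\}$ to a finite alphabet, let $\mathrm{Top}(F)$ be the set of sequences $u$ for which some $\alpha\in\mathbb Z_5$ satisfies
$$u(i)=F(i+\alpha)\quad\text{for all }i\in\mathbb Z\text{ with }i+\alpha\ne0.$$
Any such $\alpha$ is called a *phase* of $u$.

**Lemma 3.4.** *If $F$ is one of $\delta$, $(\delta,\pi_G)$, $(\delta,\pi_H)$, then $\mathrm{Top}(F)$ is an effectively closed $\mathbb Z$-subshift.*

*Proof.* For $\eta\neq0$, the value $F(\eta)$ is computed from finitely many digits of $\eta$. If $\alpha$ is not a phase of $u$, this is therefore witnessed by one symbol $u(i)$ and finitely many digits of $\alpha$, and these witnesses can be enumerated. So the set of pairs $(\alpha,u)$ in which $\alpha$ is a phase of $u$ is compact, and its projection $\mathrm{Top}(F)$ is a subshift. By compactness, a word is absent from $\mathrm{Top}(F)$ exactly when finitely many witnesses exclude all its extensions for all $\alpha$. This condition is recursively enumerable. ∎

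### 3.3 A sofic clock

The columns of level $n$ must recognize the rows of level $n$, although the alphabet cannot store $n$. We arrange this with a third, diagonal sequence. Toeplitz layers running in several directions were also used in [6].

Let $\mathtt{Clock}$ be the set of $\mathbb Z^2$-configurations
$$(i,j)\mapsto(u(i),\,u'(j),\,d(i+j)),\qquad u\in\mathrm{Top}(\delta,\pi_H),\quad u'\in\mathrm{Top}(\delta,\pi_G),\quad d\in\mathrm{Top}(\delta),$$
that obey the following rule:

> If $u(i)$ and $u'(j)$ have the same digit $e$, then $d(i+j)\in\{e,2e\}$.

Here the digit of a symbol is its $\delta$-component. A position is *marked* if its three digits are $(1,1,2)$.

**Lemma 3.5.**

1. *$\mathtt{Clock}$ is sofic.*
2. *It contains a configuration in which $u$ and $u'$ both have phase $1/3$.*
3. *Consider a configuration of $\mathtt{Clock}$ in which $u$ has phase $\alpha$ and $u'$ has phase $\beta$. If $i+\alpha\neq0$ and $j+\beta\ne0$, then $(i,j)$ is marked if and only if $i+\alpha$ and $j+\beta$ lie in the same set $L_n$.*

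*Proof.* Each of the three layers is sofic by Lemma 3.4 and Theorem 2.3, applied up to an automorphism of $\mathbb Z^2$. The additional rule is local. This gives (1).

If $\delta(\eta)=\delta(\theta)=e$, then $\eta+\theta\ne0$ and
$$\delta(\eta+\theta)=\begin{cases}2e&\text{if }\nu(\eta)=\nu(\theta),\\ e&\text{otherwise.}\end{cases}\tag{$*$}$$
Hence the sequences with phases $1/3$, $1/3$ and $2/3$ obey the rule, which gives (2).

For (3), let $\gamma$ be a phase of $d$, and suppose that $\varepsilon=\gamma-\alpha-\beta$ is non-zero. Choose integers $i,j$ with
$$i+\alpha\equiv j+\beta\equiv\varepsilon\pmod{5^{\nu(\varepsilon)+1}}.$$
Then $u(i)$ and $u'(j)$ both have digit $e=\delta(\varepsilon)$. On the other hand $i+j+\gamma\equiv3\varepsilon$, so $d(i+j)=3e\notin\{e,2e\}$. This contradicts the rule. Thus $\gamma=\alpha+\beta$, and (3) follows from $(*)$. ∎

### 3.4 Proof of Theorem 3.1

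Fix a nearest neighbour $\mathbb Z^2$-SFT $Y$ and a $1$-block factor map from $Y$ onto $\mathtt{Clock}$. Each symbol of $Y$ thus displays an instruction of $I_G$ and an instruction of $I_H$, and is either marked or not.

We define a $(G\times H)$-subshift $\mathtt{Final}$. Its configurations have the following layers.

- Layers depending only on $g$: a configuration $x\in A^G$, a flow $f_G$ on $G$, an instruction $\iota_H(g)\in I_H$, and an *alarm* $\lambda_G(g)\in\{0,1\}$.
- Layers depending only on $h$: a configuration $y\in B^H$, a flow $f_H$ on $H$, an instruction $\iota_G(h)\in I_G$, and an alarm $\lambda_H(h)\in\{0,1\}$.
- Layers depending on $(g,h)$: a symbol $z(g,h)$ of $Y$, register values $r_G(g,h)\in A$ and $r_H(g,h)\in B$, and one memory for each machine.

A site $(g,h)$ is *marked* if $z(g,h)$ is. We impose these rules for all $(g,h)$.

- **(R1)** The *plane* $(i,j)\mapsto z(f_G^i(g),f_H^j(h))$ belongs to $Y$. The instructions displayed by $z(g,h)$ are $\iota_G(h)$ and $\iota_H(g)$.
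- **(R2)** $r_G(\cdot,f_H(h))=M_x(\iota_G(h))\,r_G(\cdot,h)$.
- **(R3)** If $(g,h)$ is marked, the memory of the first machine at $(g,f_H(h))$ results from its memory at $(g,h)$ by executing $\iota_G(h)$ with register value $r_G(g,h)$. If $(g,h)$ is not marked, the two memories are equal.
- **(R4)** If $(g,h)$ is marked, $\iota_G(h)=\mathtt{end}$, and the flag of the first machine at $(g,h)$ is $1$, then $\lambda_G(g)=1$.
- **(R5)** If $(g,h)$ is marked, then $\lambda_G(g)$ and $\lambda_H(h)$ are not both $1$.

We also impose the mirror images of (R2)–(R4) for the second machine, obtained by exchanging $G$ with $H$ and $x$ with $y$.

Independence of a layer from one coordinate is a local condition, and so is being a flow. Rule (R1) is local because $Y$ is nearest neighbour. The other rules only compare sites at bounded distance. Hence $\mathtt{Final}$ is an SFT. We shall prove that its projection to the layers $x\otimes y$ is $Z_{\mathcal C}$.

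By the *phases* $\alpha,\beta$ of a plane we mean any phases of the sequences $u,u'$ in its image in $\mathtt{Clock}$.

**Claim 3.6.** *Assume (R1)–(R3). Let $\alpha,\beta$ be phases of the plane based at $(g_0,h_0)$. Let $i+\alpha\in L_{n_k}$, put $g=f_G^i(g_0)$, and let $J$ be a $(k+1)$-block for $\beta$. Then the marked sites $(g,f_H^j(h_0))$, $j\in J$, carry the letters of $P_k$ in order. At the $\mathtt{end}$ of the subprogram $\mathrm{Check}(vp_k)$, the flag is $1$ if and only if $vp_k$ appears in $x$ at $g$.*

*Proof.* By (R1), $\iota_G(f_H^j(h_0))=\pi_G(j+\beta)$ for $j\in J$. By Lemma 3.5(3), the marked sites are those with $j+\beta\in L_{n_k}$. By Lemma 3.3(2), they spell $P_k$, and the word between two consecutive ones is neutral.

Rule (R2) applies each instruction to the register on the whole of $G$. Each intervening word therefore returns the entire register to its previous value. By (R3), it also leaves the memory of $g$ unchanged. Consequently, the registers and memories seen at the marked sites are those of an uninterrupted execution of $P_k$ by $g$. Lemma 3.2 now applies. ∎

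The mirror statement holds for the second machine and $Q_k$.

**Claim 3.7.** *For every configuration of $\mathtt{Final}$, we have $x\otimes y\in Z_{\mathcal C}$.*

*Proof.* Suppose that $p_k$ appears in $x$ at $g_0$ and that $q_k$ appears in $y$ at $h_0$. Let $\alpha,\beta$ be phases of the plane based at $(g_0,h_0)$. Choose $0\le i,j<5^{n_k+1}$ with $i+\alpha\in L_{n_k}$ and $j+\beta\in L_{n_k}$. Put $g=f_G^i(g_0)$ and $h=f_H^j(h_0)$.

As $S_G$ is symmetric and contains the identity, $g_0=gv$ for some word $v$ of length $5^{n_k+1}$. Then $vp_k$ appears in $x$ at $g$, and $\mathrm{Check}(vp_k)$ is part of $P_k$. Claim 3.6 and (R4) give $\lambda_G(g)=1$. Symmetrically, $\lambda_H(h)=1$. But $(g,h)$ is marked by Lemma 3.5(3), contradicting (R5). ∎

**Claim 3.8.** *Every $x\otimes y\in Z_{\mathcal C}$ is the projection of a configuration of $\mathtt{Final}$.*

*Proof.* Take flows $f_G,f_H$ with only infinite orbits, and choose a base point in each orbit. Let $\tau(g)\in\mathbb Z$ and $\tau(h)\in\mathbb Z$ be the positions of $g$ and $h$ relative to their base points. Let $\hat z\in Y$ lie above the configuration of Lemma 3.5(2), and set
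$$z(g,h)=\hat z(\tau(g),\tau(h)),\qquad \iota_G(h)=\pi_G(\tau(h)+\tfrac13),\qquad\iota_H(g)=\pi_H(\tau(g)+\tfrac13).$$
Then (R1) holds. Say that an element $g$ or $h$ has *rank* $k$ if its position plus $1/3$ lies in $L_{n_k}$.

Set $r_G(\cdot,h)=0$ at each base point $h$. The maps $M_x(\iota)$ are bijections and the orbits of $f_H$ are infinite, so this extends uniquely to a layer satisfying (R2).

If $g$ has no rank, every marked site $(g,h)$ has $\iota_G(h)=\mathtt{nop}$, and we give $g$ a constant memory. If $g$ has rank $k$, then along each orbit of $f_H$ its marked sites spell $\cdots P_kP_kP_k\cdots$. Let the copy be the value stored by the most recent marked $\mathtt{save}$, or $0$ if $P_k$ contains no $\mathtt{save}$. Let the flag be the value obtained by executing the marked instructions from the most recent marked $\mathtt{start}$ onwards. This satisfies (R3).

Set $\lambda_G(g)=1$ exactly when $g$ has some rank $k$ and $p_k$ appears somewhere in $x$. Every position of rank $k$ lies in a $(k+1)$-block. So by Claim 3.6, a flag equal to $1$ at a marked $\mathtt{end}$ above an element of rank $k$ implies that $p_k$ appears in $x$. Thus (R4) holds. Define the layers of the second machine symmetrically.

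Finally, suppose that $(g,h)$ is marked and both alarms are $1$. By Lemma 3.5(3), $g$ and $h$ have the same rank $k$. Then $p_k$ appears in $x$ and $q_k$ appears in $y$, which is impossible in $Z_{\mathcal C}$. Hence (R5) holds. ∎

Claims 3.7 and 3.8 show that $Z_{\mathcal C}$ is a $1$-block factor of $\mathtt{Final}$. For the last assertion of Theorem 3.1, take $|B|=1$ and pair each forbidden coding with the empty coding. ∎

## 4 Consequences and remarks

We first characterize the sofic split subshifts. We then turn to general actions, and finally to aperiodicity.

### 4.1 Which pullbacks are sofic

An SFT can exploit relations of the group that no algorithm enumerates. The next lemma bounds how much it can gain in this way.

**Lemma 4.1** (Jeandel [17, Section 3]). *Let $Y$ be an SFT on a finitely generated group $\Gamma$. The set of codings that appear in no configuration of $Y$ is enumeration reducible to $\mathrm{WP}(\Gamma)$.*

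*Proof.* A configuration of $Y$ is a labelling of words which obeys the local rules at every word, and which gives $w$ and $w'$ the same label whenever $w^{-1}w'\in\mathrm{WP}(\Gamma)$. A coding $p$ never appears exactly when these constraints are incompatible with the labels prescribed by $p$. By compactness, this happens exactly when finitely many of them are already incompatible. A finite system of constraints involves a finite subset of $\mathrm{WP}(\Gamma)$, and its satisfiability is decidable. ∎

To show that this bound is attained, we use a colouring which certifies that words are non-trivial. For a finite set $D\subset S_G^*$, call a colouring $\chi$ of $G$ *$D$-periodic at $g$* if
$$\chi(gt)=\chi(gwt)\quad\text{for all }w\in D\text{ and all }t\in S_G^*\text{ with }|t|\le|w|^2.$$
If $D\subset\mathrm{WP}(G)$, every colouring is $D$-periodic everywhere.

**Lemma 4.2.** *There is a colouring $\chi_G$ of $G$ with finitely many colours which is $D$-periodic nowhere whenever $D\not\subset\mathrm{WP}(G)$.*

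*Proof.* The Cayley graph of $G$ has a finite vertex colouring $\chi_G$ in which no simple path $v_1,\dots,v_{2n}$ satisfies $\chi_G(v_i)=\chi_G(v_{n+i})$ for all $i\le n$; see [1, 2]. We give a quantitative form of the aperiodicity argument in [2].

We show by induction on $n$ that for every $u\ne1_G$ of word length $n$ and every $g\in G$, there is $t$ of length at most $n^2$ with $\chi_G(gt)\ne\chi_G(gut)$. Let $u_0=1_G,u_1,\dots,u_n=u$ be a geodesic, and consider the path
$$gu_0,\dots,gu_{n-1},\ guu_0,\dots,guu_{n-1}.$$
If this path is simple, then some $t=u_i$ works.

Otherwise $u_i=uu_j$ for some $i,j<n$, because each half of the path is simple. Then $u'=u_j^{-1}uu_j=u_j^{-1}u_i$ is non-trivial and has length less than $n$. The induction hypothesis for $u'$ at $gu_j$ gives $t'$ with
$$\chi_G(gu_jt')\ne\chi_G(gu_ju't')=\chi_G(guu_jt').$$
Take $t=u_jt'$, whose length is at most $(n-1)+(n-1)^2\le n^2$. ∎

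**Theorem 4.3.** *Let $G$ and $H$ be infinite finitely generated groups. A split subshift $Z$ is sofic if and only if $Z=Z_{\mathcal C}$ for some $\mathcal C\le_e\mathrm{WP}(G\times H)$. In particular, a $G$-subshift has a sofic pullback if and only if it equals $X_{\mathcal C}$ for some $\mathcal C\le_e\mathrm{WP}(G\times H)$. For recursively presented $G$ and $H$, this means that it is effectively closed.*

*Proof.* Suppose that $Z$ is a $1$-block factor of an SFT $Y$. Let $\mathcal C$ be the set of all pairs $(p,q)$ that appear together in no configuration of $Z$, so that $Z=Z_{\mathcal C}$. A pair lies in $\mathcal C$ exactly when each of its finitely many lifts to the alphabet of $Y$ is absent from $Y$. Lemma 4.1 gives $\mathcal C\le_e\mathrm{WP}(G\times H)$.

Conversely, let $\mathcal C\le_e\mathrm{WP}(G\times H)$. A word is trivial in $G\times H$ exactly when both of its projections are trivial. So there is a recursively enumerable set $W$ of tuples $(p,q,D,E)$ with
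$$\mathcal C=\{(p,q):\ (p,q,D,E)\in W\text{ for some }D\subset\mathrm{WP}(G),\ E\subset\mathrm{WP}(H)\}.$$
Consider configurations $(x,\chi)\otimes(y,\chi')$, where $\chi$ and $\chi'$ take values in the colour sets of $\chi_G$ and $\chi_H$. For each $(p,q,D,E)\in W$, forbid the conjunction of these two events:

- $p$ appears in $x$ at a point where $\chi$ is $D$-periodic;
- $q$ appears in $y$ at a point where $\chi'$ is $E$-periodic.

Each prohibition amounts to a finite list of pairs of codings, computable from the tuple. The resulting split subshift $Z'$ is therefore sofic by Theorem 3.1.

Forgetting the colourings maps $Z'$ into $Z_{\mathcal C}$, because the periodicity conditions hold automatically when $D$ and $E$ consist of trivial words. This map is onto. Indeed, with $\chi=\chi_G$ and $\chi'=\chi_H$, Lemma 4.2 shows that no other tuple can be violated. Hence $Z_{\mathcal C}$ is sofic. The statements about pullbacks are the case $|B|=1$. ∎

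### 4.2 The case of non-expansive actions

**Theorem 4.4.** *Let $G$ and $H$ be finitely generated groups with $H$ infinite, and let $(X,T)$ be an effectively closed $G$-dynamical system. Its pullback to $G\times H$ is a factor of an SFT in each of the following cases:*

- *(a) $G$ is infinite and $(X,T)$ is a factor of an effectively closed subshift;*
- *(b) $G$ is non-amenable;*
- *(c) $H=H_1\times H_2$ with $H_1$ and $H_2$ infinite.*

*Proof.* Case (a) is immediate from Theorem 3.1.

For the other cases we use the following observation. Suppose that an algorithm computes each bit of a sequence $\xi(g)\in\{0,1\}^{\mathbb N}$ by reading finitely many symbols of a configuration at positions $gw$, with $w$ a word. Then the requirement
$$\xi(g)\in X\quad\text{and}\quad\xi(gs)=T^{s^{-1}}\xi(g)\qquad\text{for all }g\in G,\ s\in S_G\tag{$**$}$$
defines an effectively closed subshift. Indeed, we can enumerate the finite records of readings that witness a violation, and these records are codings. Under $(**)$ we have $\xi(g^{-1})=T^g\xi(1_G)$. So the continuous map sending a configuration to $\xi(1_G)$ is equivariant.

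(b) We store a sequence at each group element using a paradoxical decomposition, following [7, 8]. After enlarging $S_G$, non-amenability provides injections $m_0,m_1\colon G\to G$ with disjoint images and with $g^{-1}m_i(g)\in S_G$; see [13, Section 4.9]. The points $m_0^nm_1(g)$, for $(n,g)\in\mathbb N\times G$, are then pairwise distinct.

Consider configurations consisting of a layer $z\in\{0,1\}^G$ and two arbitrary maps $\mu_0,\mu_1\colon G\to G$, each recorded by its displacements $g^{-1}\mu_i(g)\in S_G$. Put $\xi(g)_n=z(\mu_0^n\mu_1(g))$ and impose $(**)$. Taking $\mu_i=m_i$ lets us prescribe all the sequences $\xi(g)$ independently, so the equivariant map to $X$ is onto. Now apply (a).

(c) The Toeplitz coding of [4, Section 3.1] provides an effectively closed $\mathbb Z$-subshift $\Theta$ and a computable shift-invariant surjection $\Phi\colon\Theta\to\{0,1\}^{\mathbb N}$. On $G\times H_1$, consider configurations consisting of a flow $f$ on $H_1$, independent of $g$, and a layer $z$ such that every sequence $j\mapsto z(g,f^j(h))$ lies in $\Theta$. Let $\xi(g,h)$ be the image of this sequence under $\Phi$. Require that $\xi(g,hs')=\xi(g,h)$ for all generators $s'$ of $H_1$, and that $(**)$ hold in the variable $g$.

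This defines an effectively closed $(G\times H_1)$-subshift, which maps equivariantly to the pullback of $(X,T)$. The map is onto. Given $\xi_0\in X$, take a flow with only infinite orbits, and write a $\Phi$-preimage of $T^{g^{-1}}\xi_0$ on each orbit in $\{g\}\times H_1$. Finally, apply Theorem 3.1 to the infinite groups $G\times H_1$ and $H_2$. ∎

Restricting the action in (c) to $G$ gives [4, Theorem 3.1]. Case (a) covers all expansive effectively closed actions of infinite groups, since these are conjugate to effectively closed subshifts; see [8, Section 2.3].

One cannot drop all three hypotheses. For $G=H=\mathbb Z$, Jeandel's mirror shift gives an effectively closed action that is not even a factor of a subaction of a $\mathbb Z^2$-SFT; see [8, Section 3]. For pullbacks there is a complete answer whenever $H$ has more than one end.

**Proposition 4.5.** *Let $G$ and $H$ be infinite finitely generated groups, and suppose that $H$ has more than one end. The pullback of a $G$-dynamical system $(X,T)$ is a factor of a $(G\times H)$-SFT if and only if $(X,T)$ is a factor of a $G$-subshift $X_{\mathcal C}$ with $\mathcal C\le_e\mathrm{WP}(G\times H)$.*

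*Proof.* Sufficiency follows from Theorem 4.3. For necessity, let $\varphi\colon Y\to X$ be a factor map onto the pullback. We may assume that the SFT $Y$ is nearest neighbour for the generators $(s,1_H)$ and $(1_G,s')$. Choose a finite set $K\subset H$ whose complement in the Cayley graph has two distinct infinite components $U$ and $V$.

Suppose that $y,y'\in Y$ agree on $G\times K$. Let $y''$ equal $y$ on $G\times U$ and $y'$ elsewhere. Then $y''\in Y$. The set $U$ contains balls of arbitrarily large radius, so suitable $H$-translates of $y$ and $y''$ agree on arbitrarily large balls around the identity. Since $\varphi$ is uniformly continuous and $H$-invariant, $\varphi(y)=\varphi(y'')$. The same argument with $V$ gives $\varphi(y')=\varphi(y'')$.

Thus $\varphi(y)$ depends only on $y|_{G\times K}$. These restrictions form a $G$-subshift, whose symbols are patterns on $K$. By compactness, $\varphi$ induces a factor map from this subshift onto $(X,T)$. By Lemma 4.1, the set of codings absent from this subshift is enumeration reducible to $\mathrm{WP}(G\times H)$. ∎

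In particular, if $G$ is amenable and $H$ has more than one end, no system of infinite topological entropy can be simulated in this sense. We do not know whether Theorem 4.4(c) extends to every one-ended group $H$.

### 4.3 Strongly aperiodic SFTs in direct products

**Theorem 4.6.** *Let $G$ and $H$ be infinite finitely generated groups. Then $G\times H$ admits a non-empty strongly aperiodic SFT if and only if $\mathrm{coWP}(G\times H)\le_e\mathrm{WP}(G\times H)$.*

*Proof.* The condition is necessary for every finitely generated group, by Jeandel [17, Section 3].

Assume that it holds. Let $X_G$ be the set of colourings of $G$, with the colours of $\chi_G$, that are $\{w\}$-periodic nowhere for every $w\in\mathrm{coWP}(G)$. This subshift contains $\chi_G$ by Lemma 4.2. The shift acts freely on it: if $\sigma^g\chi=\chi$ and $w$ represents $g^{-1}$, then $\chi$ is $\{w\}$-periodic at $1_G$, and so $g=1_G$.

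Define $X_H$ in the same way, and let
$$Z=\{\chi\otimes\chi':\chi\in X_G,\ \chi'\in X_H\}.$$
Then $Z$ is non-empty and $G\times H$ acts freely on it. Each non-trivial word of $G$ or $H$ contributes a computable finite list of forbidden codings, which we pair with the empty coding. Hence $Z=Z_{\mathcal C}$ for a set $\mathcal C$ with
$$\mathcal C\le_e\mathrm{coWP}(G\times H)\le_e\mathrm{WP}(G\times H).$$
By Theorem 4.3, $Z$ is a factor of an SFT. An extension of a free action is free, so this SFT is non-empty and strongly aperiodic. ∎

**Corollary 4.7.** *Let $\Gamma$ be a recursively presented group commensurable to a direct product of two infinite finitely generated groups. Then $\Gamma$ admits a non-empty strongly aperiodic SFT if and only if its word problem is decidable.*

*Proof.* Admitting such an SFT is a commensurability invariant of finitely generated groups [12]. So are recursive presentability and decidability of the word problem. For a recursively presented group, the condition of Theorem 4.6 says that both the word problem and its complement are recursively enumerable. ∎

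For example, $G\times\mathbb Z$ admits a non-empty strongly aperiodic SFT for every infinite finitely generated group $G$ with decidable word problem. Theorem 4.6 also reaches groups that are not recursively presented. Every finitely generated simple group satisfies $\mathrm{coWP}\le_e\mathrm{WP}$ [17], and this property passes to direct products. Hence $G\times\mathbb Z$ admits such an SFT for every infinite finitely generated simple group $G$.
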